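# The Gromov–Witten theory of surfaces with a holomorphic two-form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute in closed form all descendant Gromov–Witten invariants of every smooth complex projective surface with $p_g>0$. We deduce the Virasoro conjecture for these surfaces in all genera. On the way we prove the Kiem–Li conjecture for arbitrary canonical divisors, including non-reduced ones, and Lee's spin Gromov–Witten/Hurwitz correspondence for all spin curves.

## 1. Introduction

### 1.1 Previous results

Let $S$ be a smooth projective surface with $p_g>0$ and canonical class $K$. Taubes [Ta] identified its counts of embedded curves with Seiberg–Witten invariants. For descendant invariants, the best results known to me are the following.

* If $S$ has a *smooth* canonical divisor, its invariants reduce to local invariants of spin curves (Lee–Parker [LP1], Kiem–Li [KL1, KL2]). Kiem and Li conjectured this reduction for all minimal surfaces of general type with $p_g>0$ [KL1, Conjecture 1.2]. They announced it for a class that includes reduced canonical divisors.
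* The stationary invariants of a spin curve were known in degrees 1 and 2 [MP, KL1], and when there are no insertions [EOP, Gu, LP3]. Lee [Le] conjectured a formula in all degrees. Giacchetto, Kramer, Lewański and Sauvaget [GKLS] solved the theory of $\mathbb P^1$ and reduced Lee's conjecture to a conjectural degeneration formula.
* The Virasoro conjecture is known for semisimple targets [Gi, Te] and curves [OP]. Guo, Wu and You [GWY] recently proved it for varieties that degenerate suitably to known cases, including Enriques surfaces. They also report a proof for complete intersections announced by OpenAI.

Our results need no hypothesis on the canonical divisor and no degeneration of $S$. In particular they apply to rigid surfaces.

### 1.2 Results

Let $t_k=\sum_a t_k^a\gamma_a$, where $\{\gamma_a\}$ is a basis of $H^*(S,\mathbb C)$ and $t^a_k$ has the parity of $\gamma_a$. Each $t_k$ is even, so $t=(t_0,t_1,\dots)$ can be substituted into a power series in $x=(x_0,x_1,\dots)$. Put
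$$Z_S=\exp\sum_{g,n,\beta}\frac{q^\beta}{n!}\Big\langle\Big(\sum_k\tau_k(t_k)\Big)^{n}\Big\rangle_{g,\beta}=Z_S^0\,Z'_S ,$$
where $\beta\in H_2(S,\mathbb Z)$ and $Z^0_S$ is the classical contribution of $\beta=0$. We omit the genus variable, since the dimension constraint determines the genus.

A strict partition $\lambda$ is a finite set of positive integers, with sum $|\lambda|$ and cardinality $\ell(\lambda)$. Set
$$w_\lambda=\prod_{a\in\lambda}\frac{2^{a-1}}{(a!)^2}\prod_{\substack{a,b\in\lambda\\ a<b}}\Big(\frac{b-a}{b+a}\Big)^2,\qquad u_k=\frac{(-1/4)^k}{(2k+1)!!}.$$
We construct universal series $\Phi_\lambda(x),\Psi_\lambda(x)$ without constant term. For a divisor class $\delta$ and a sign $\epsilon$, put
$$Z(\delta,\epsilon)=\sum_\lambda\epsilon^{\ell(\lambda)}q^{|\lambda|\delta}\,w_\lambda^{-\delta\cdot\delta}\exp\int_S\big(\delta\,\Phi_\lambda(t)+\delta^2\,\Psi_\lambda(t)\big).$$

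**Theorem 1.** *Let $p_g(S)>0$. Let $S_0$ be the minimal model and $E_j$ the exceptional classes (total transforms). Then $Z'_S=Z_{\min}\prod_jZ(E_j,1)$, where:*

1. *$Z_{\min}=1$ if $S_0$ is K3 or abelian.*
2. *$Z_{\min}=Z\big(K_{S_0},(-1)^{\chi(\mathcal O_S)}\big)$ if $S_0$ is of general type.*
3. *If $S_0$ is elliptic over a curve of genus $h$, with fibre $F$ and multiple fibres $m_iF_i$, then*
$$Z_{\min}=Z(F,-1)^{2h-2+\chi(\mathcal O_S)}\prod_i\frac{Z(F,-1)}{Z(F_i,-1)}.$$

To write the universal series, define $\varphi_a\in\mathbb Q[a][[x]]$ and $\Lambda(a,b)\in\mathbb Q[a,b][[x]]$ by
$$\varphi_a=a+\sum_{l\ge1}u_{l-1}x_l\,\varphi_a^{2l-1},\qquad \Lambda(a,b)=\log\frac{\varphi_a+\varphi_b}{a+b}-\log\frac{\varphi_a-\varphi_b}{a-b}.$$
With $H_l=\sum_{j=1}^l\frac2{2j-1}$, put
$$J_a=2a\log(\varphi_a/a)+\sum_{l\ge2}(H_l-2)\,u_{l-1}x_l\,\varphi_a^{2l-1}.$$
Let $\sum_b^{\rm reg}$ be the linear map $b^j\mapsto\zeta(-j)$, and write $\partial_k=\partial/\partial x_k$.

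**Theorem 2.** *At $x_0=0$,*
$$\partial_k\Phi_\lambda=u_k\sum_{a\in\lambda}\varphi_a^{2k+1},\qquad \Psi_\lambda=\sum_{a\in\lambda}\Big(J_a+\sum_{b\in\lambda}\Lambda(a,b)-{\sum_b}^{\rm reg}\Lambda(a,b)\Big).$$
*The dependence on $x_0$ is fixed by $\partial_0\Phi_\lambda=|\lambda|+\sum_k x_{k+1}\partial_k\Phi_\lambda$ and $\partial_0\Psi_\lambda=\sum_k x_{k+1}\partial_k\Psi_\lambda$.*

**Theorem 3.** *The Virasoro conjecture holds for every smooth projective surface with $p_g>0$, in all genera and curve classes and with all insertions.*

A spin curve $(D,L)$ is a smooth connected projective curve with $L^2\cong\omega_D$. Its sign is $\epsilon=(-1)^{h^0(L)}$. Let $Z_{D,L}$ be the analogue of $Z'_S$ for the localized invariants of $\mathrm{Tot}(L)$, recalled in §2.

**Theorem 4 (Kiem–Li conjecture).** *Let $S$ be minimal of general type with $p_g>0$. There are a spin curve $(D,L)$ of genus $K^2+1$ and sign $(-1)^{\chi(\mathcal O_S)}$, and a ring homomorphism $\rho:H^*(S)\to H^*(D)$ with $\int_D\rho(\gamma)=\int_SK\gamma$, such that $Z'_S(t)=Z_{D,L}(\rho(t))$ under $q^d\mapsto q^{dK}$.*

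**Theorem 5.** *Let $(D,L)$ have genus $h$ and sign $\epsilon$, and let $x$ be the $H^0$-component of $t$. Then*
$$Z_{D,L}=\sum_\lambda\epsilon^{\ell(\lambda)}q^{|\lambda|}w_\lambda^{1-h}\exp\Big(\int_D\Phi_\lambda(t)+(h-1)\Psi_\lambda(x)\Big).$$

Write $\langle\ \rangle^\bullet$ for disconnected invariants with no contracted connected components. Theorem 5 contains the formula
$$\Big\langle\prod_i\tau_{k_i}(\mathrm{pt})\Big\rangle^\bullet_d=\sum_{|\lambda|=d}\epsilon^{\ell(\lambda)}w_\lambda^{1-h}\prod_i\Big(u_{k_i}\sum_{a\in\lambda}a^{2k_i+1}\Big).\tag{1}$$
The right side is the spin Hurwitz number with completed cycles, so (1) is Lee's conjecture.

**Corollary 6.** *If $p_g(S)>0$ and $\gamma_i\in H^2(S)$, then $\langle\prod_i\tau_{k_i}(\gamma_i)\rangle^\bullet_\beta$ equals*
$$\sum_{\beta_1+2\beta_2+\dots=\beta}\ \prod_a\mathrm{SW}(\beta_a)\Big(\frac{(a!)^2}{2^{a-1}}\Big)^{\beta_a^2}\prod_{a<b}\Big(\frac{b+a}{b-a}\Big)^{2\beta_a\cdot\beta_b}\prod_i\Big(u_{k_i}\sum_aa^{2k_i+1}\beta_a\cdot\gamma_i\Big),$$
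*where the Seiberg–Witten invariants are normalized as in [DKO, CK].*

### 1.3 Method

The proof builds on two ideas of Kiem and Park [KP].

First, a cosection-localized class is the square-root Euler class of orthogonal data on the degeneracy locus. For a spin curve these data form an orthogonal bundle that depends only on the ramification locus of the map. It therefore extends across degenerations of the target, and only its orientation sees the nodes (§4). Its real form is the obstruction bundle of Lee and Parker [LP2].

Second, in a family a cosection is *locked* to a function on the base. Here that function is a period of the two-form. This lets us deform a neighbourhood of the canonical divisor without deforming $S$ (§2). A dimension count shows that such deformations make the divisor smooth (§3).

Regluing along annuli is inspired by Pardon [Pa]. Section 5 adapts ideas of Okounkov and Pandharipande [OP].

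## 2. Germs and deformation invariance

A *germ* is a complex surface $U$ with a holomorphic two-form $\theta$ whose divisor $D$ is compact. We freely shrink $U$ around $D$ and rescale $\theta$. We use obstruction theories, normal cones and Borel–Moore homology for analytic stacks as in [Pa, Appendix A].

Let $M$ be the stack of connected stable maps $f:C\to U$ of type $(g,n,\beta)$ with $\beta\neq0$. Its obstruction spaces relative to the stack $\mathfrak M$ of prestable curves carry the cosection
$$\sigma:H^1(f^*T_U)\to H^1(\omega_C)=\mathbb C,\qquad\xi\mapsto\theta(\xi,df).$$
By Serre duality, $\sigma$ vanishes exactly on the compact locus $M(\sigma)$ of maps into $D$.

Near $M(\sigma)$, resolve $R\pi_*f^*T_U$ by vector bundles $[E_0\to E_1]$. Let $\mathfrak c\subset E_1$ be the cone of [BF]. It lies in $\{\sigma=0\}$, as Lemma 2.1 will reprove. A Hermitian metric turns $\sigma$ into a section $\sigma^\dagger$ of $E_1$ with $\sigma(\sigma^\dagger)=|\sigma|^2$.

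On $\{\sigma=0\}$, the map $e\mapsto e+\sigma^\dagger$ vanishes only on the zero section over $M(\sigma)$. It pulls back the Thom class to a class $\kappa$ supported there. The localized class of [KL1, §2] is
$$[M]^{\rm loc}=\kappa\cap[\mathfrak c]\in H_*(M(\sigma)).$$
For a projective surface it pushes forward to the usual virtual class.

For algebraic $U$ this agrees with the class of [KL2]. Indeed, by the blow-up description of the localized Gysin map [KP, §2.1], there are two kinds of cycles to compare. Over $M(\sigma)$, both constructions are the usual Gysin map. On the blow-up along $M(\sigma)$, both intersect with minus the exceptional divisor, because $\sigma^\dagger$ is the conjugate of its equation times a nonvanishing section.

A *family of germs* is a holomorphic submersion $\mathcal U\to\Delta$ to a disc, with a relative two-form, whose central fibre is a germ. We shrink it so that:

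* the zero divisor is projective over $\Delta$ (discs transverse to $D$ give an ample divisor);
* $\mathcal U$ is diffeomorphic to $U_0\times\Delta$, and $U_0$ retracts onto $D$.

This identifies the homology and cohomology of the fibres. Fix $\beta$ and consider the holomorphic function
$$P(s)=\int_\beta\theta_s,\qquad s\in\Delta.$$
It need not vanish identically. In that case the usual deformation invariance theorem for cosections need not apply.

Let $\mathcal M$ be the stack of stable maps to the fibres. Let $\mathfrak D$ be the deformation to the normal cone of $\mathcal M\to\mathfrak M\times\Delta$, with parameter $v$. Thus $\{v=0\}$ is the relative normal cone, and $\{v\ne0\}=\mathfrak M\times\Delta\times\mathbb C^*$ is dense.

**Lemma 2.1 (locking).** *The function $P/v$ is holomorphic on the normalization of $\mathfrak D$. On $\{v=0\}$ it equals $\sigma$, up to a universal nonzero constant.*

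*Proof.* It suffices to compute the limit of $P/v$ along every arc with parameter $z$ and $v=z^n$, $n\geq1$. Such an arc gives a family $(C_z,s(z))$ and a map $f$ defined modulo $z^n$. The image of its central point in $H^1(f^*T_U)$ is the obstruction to extending $f$ modulo $z^{n+1}$ [BF, §4].

Cover $C_0$ by two Stein sets meeting in annuli: a union of discs, one on each component, and the complement of smaller discs. After slight shrinking, $f$ extends on these sets to holomorphic families $f'_z,f''_z$ of maps to $U_{s(z)}$. This follows from Siu's Stein neighbourhood theorem [Si], applied to the graphs, and Cartan's Theorem B. On the annuli,
$$f'_z-f''_z=z^n\xi+O(z^{n+1}),$$
and $\xi$ is a Čech representative of the obstruction.

Cut along the core circles of the annuli and join the two images by thin cylinders. This gives a cycle of class $\beta$. The form $\theta_{s(z)}$ vanishes on the holomorphic pieces. Hence
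$$P(s(z))=\pm z^n\oint\theta(\xi,df)+O(z^{n+1}).$$
The contour integral is $\sigma(\xi)$ up to a universal constant. ∎

**Proposition 2.2.** *The localized descendant invariants are constant in any family of germs.*

*Proof.* For a holomorphic function $g$, write $g\cdot$ for cap product with its class in $H^2_{\{g=0\}}$. These operations commute, and $g\cdot$ kills cycles contained in $\{g=0\}$. We compute on the normalization of $\mathfrak D$, push forward to $[E_1/E_0]$, and pull back to $E_1$.

Let $\mathfrak c$ be the cone of the family and $\mathfrak c_0$ the cone of the fibre over $s_0$. Let $\mathfrak D_0$ be the closure of $\{s=s_0,\ v\ne0\}$. Then $v\cdot[\mathfrak D_0]=[\mathfrak c_0]$.

*Suppose $P\equiv0$.* Then $\mathfrak c\subset\{\sigma=0\}$ by Lemma 2.1. The divisor of $s-s_0$ is $\mathfrak D_0$ plus a cycle in $\{v=0\}$. So
$$(s-s_0)\cdot[\mathfrak c]=v\cdot(s-s_0)\cdot[\mathfrak D]=[\mathfrak c_0].$$
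The localized classes are therefore the fibres of one Borel–Moore class $\kappa\cap[\mathfrak c]$ on $\mathcal M(\sigma)$. This space is proper over $\Delta$, so they are homologous.

*Suppose $P\not\equiv0$.* We show that all the localized classes vanish. If $P(s_0)\ne0$, there are no stable maps over $s_0$. Otherwise, shrink $\Delta$ around $s_0$ and let $k$ be the order of the zero. The divisor of $P/v$ is $k\mathfrak D_0$ plus a cycle in $\{v=0\}$. Hence, on $\{\sigma=0\}$,
$$k[\mathfrak c_0]=v\cdot(P/v)\cdot[\mathfrak D]=\sigma\cdot[\mathfrak c].$$
So $k\,\kappa\cap[\mathfrak c_0]$ is the cap product of $[\mathfrak c]$ with the pullback of the Thom class of $E_1\oplus\mathbb C$ by $e\mapsto(e+\sigma^\dagger,\sigma(e))$.

Deform this map to $(e+\sigma^\dagger,\sigma(e)-r)$ with $0\le r\le1$. A zero requires $|\sigma|^2+r=0$, so there are none for $r>0$. Thus the pulled-back class is zero, even with supports in $\mathcal M(\sigma)$. ∎

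## 3. Smoothing the canonical divisor

Call two germs *equivalent* if they are joined by a finite chain of families. Recall that $D$ is *numerically connected* if $A\cdot B>0$ whenever $D=A+B$ with $A,B$ effective and nonzero.

**Proposition 3.1.**

(a) *A germ with numerically connected divisor is equivalent to one whose divisor is reduced and numerically connected.*

(b) *A germ with divisor $nF$, where $F$ is reduced, deforms to one with divisor $nF'$, where $F'$ is smooth. The latter is equivalent to the total space of the normal bundle of $F'$, with a form that is locally $y^n\,dz\wedge dy$ for a linear fibre coordinate $y$.*

### The regluing construction

Write $D=\sum m_iC_i$ and $D'=D-D_{\rm red}$. At a general point of each $C_i$, choose coordinates $(z,y)$, with $|z|<4$, in which $\theta=y^m\,dz\wedge dy$ and $m=m_i$. Conditions on $|z|$ will refer to the union of these disjoint charts. Shrink $U$ so that the sets $\{|z|\le r\}$, $r<4$, are closed.

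By [Si], $D\setminus\{|z|\le\frac12\}$ has a Stein neighbourhood $U'$ in $U\setminus\{|z|\le\frac12\}$. Choose a neighbourhood $U^\circ\Subset U'$ of $D\setminus\{|z|\le1\}$ that meets $\{|z|\le2\}$ in $\{1<|z|\le2,\ |y|<\varrho\}$.

In each chart, let $\mathcal W$ be the Banach algebra of series $\sum_{k\in\mathbb Z,\,j\ge0}c_{kj}z^ky^j$ with norm
$$\sum|c_{kj}|\max(1,2^k)\varrho^j.$$
Let $\mathcal B$ be the Banach space of bounded holomorphic two-forms on $U^\circ$ whose coefficient in each chart lies in $\mathcal W$.

Let $\eta\in\mathcal B$ be small, and write $\eta=g\,dz\wedge dy$ in a chart. We solve
$$\frac{Y^{m+1}}{m+1}+\sum_{j=0}^{m-2}a_j(z)\frac{Y^{j+1}}{j+1}+c(z)=\int_0^y(y^m+g)\,dy$$
for small $Y-y,\ a_j,\ c$ in $\mathcal W$, with $a_j$ and $c$ independent of $y$. The derivative of the left side at the origin is
$$(\dot Y,\dot a,\dot c)\mapsto y^m\dot Y+\sum\dot a_j\frac{y^{j+1}}{j+1}+\dot c,$$
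which is an isomorphism. By the inverse function theorem there is a unique small solution, and it is holomorphic in $\eta$. It satisfies
$$\theta+\eta=\Big(Y^m+\sum_{j\le m-2}a_j(z)Y^j\Big)dz\wedge dY.\tag{2}$$
To first order in $\eta$, the function $a_j$ is the coefficient of $y^j$ in $g$.

Let $\Pi(\eta)$ be the collection of the polar parts (negative powers of $z$) of all the $a_j$. Then $\Pi$ is a holomorphic map from a neighbourhood of $0\in\mathcal B$ to a Banach space $\mathcal P$ of summable sequences.

Suppose $\eta_s$ is a holomorphic arc with $\eta_0=0$ and $\Pi(\eta_s)=0$. For small $s$, the pair $(z,Y)$ is a coordinate system on $\{1<|z|<2,\ |y|<\varrho/2\}$. Trim each end of $U^\circ$ to $\{1<|z|<2,\ |Y|<\varrho/4\}$ and fill it in with the bidisc $\{|z|<2,\ |Y|<\varrho/4\}$. The form (2) extends over the bidisc. We obtain a family of germs $(U_s,\theta_s)$ deforming $(U,\theta)$.

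### Proof of Proposition 3.1(a)

*Step 1: extension of sections.* We claim that a section of $K_U|_{D'}$ over $D'\setminus\{|z|\le1\}$, with polar parts in $\mathcal P$, is the restriction of an element of $\mathcal B$.

Its polar part $p=\sum p_j(z)y^j\,dz\wedge dy$ is holomorphic for $|z|>1$. Solving a Cousin problem on $U'$ gives a form $\eta_1$ on $U'\setminus\{|z|\le1\}$ such that $\eta_1-p$ extends holomorphically to $U'\cap\{|z|<4\}$. The given section minus $\eta_1$ extends to $D'\cap U'$. By Theorem B it lifts to a form $\eta_2$ on $U'$. Then $\eta_1+\eta_2$ lies in $\mathcal B$, which proves the claim.

*Step 2: the linearization.* Compute the cohomology of $K_U|_{D'}$ using the Stein cover by $\{|z|<2\}$ and the complement of $\{|z|\le1\}$. Step 1 gives two facts.

* The image of $d\Pi$ contains the kernel of $\mathcal P\to H^1(K_U|_{D'})$. So it has codimension at most $h^1(K_U|_{D'})$, and is therefore closed.
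* The restriction map $\ker d\Pi\to H^0(K_U|_{D'})$ is onto.

Choose a complement $O$ to the image. Choose $H\subset\ker d\Pi$ mapping isomorphically onto $H^0(K_U|_{D'})$. A surjection of Banach spaces onto $\ell^1$ splits, by lifting the basis vectors boundedly. Applying this to $\mathcal B\oplus O\to\mathcal P$ shows that $d\Pi$ has a bounded right inverse on its image.

The implicit function theorem now gives a holomorphic map
$$h\mapsto\eta(h)=h+O(|h|^2)$$
near $0\in H$ with $\Pi(\eta(h))\in O$.

*Step 3: the dimension count.* Suppose $D'\ne0$. Since $K_U=\mathcal O(D)$, Riemann–Roch and adjunction give
$$\dim H-\dim O\ \ge\ \chi(K_U|_{D'})=D\cdot D'-\tfrac12D'\cdot(D'+D)=\tfrac12\,D'\cdot D_{\rm red}>0.$$
So the analytic set $\{\Pi(\eta(h))=0\}$ contains a nonconstant arc through $0$. Along it, $\eta_s=s^kh_k+O(s^{k+1})$ with $h_k|_{D'}\ne0$.

The curve $D'$ has no embedded points, and each of its components meets a chart. Hence some $a_j$ is not identically zero for small $s\ne0$. The polynomial in (2) has no $Y^{m-1}$ term. In that chart it therefore has at least two distinct roots for general $z$.

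*Step 4: iteration.* A component of the new divisor $D_s$ has homology class $\sum n_i[C_i]$, where $n_i\ge0$ is its degree over the $i$-th $z$-disc. The $n_i$ are not all zero, because $U^\circ$ contains no compact curve.

Consequently a decomposition of $D_s$ gives a homologous decomposition of $D$, so $D_s$ is numerically connected. Moreover, a class $\alpha\in H^2(U,\mathbb Z)$ that is positive on every $C_i$ is positive on every component of $D_s$. By Step 3,
$$\alpha\cdot D_{\rm red}<\alpha\cdot(D_s)_{\rm red}\le\alpha\cdot D_s=\alpha\cdot D.$$
Repeat the construction, keeping the same $\alpha$. After finitely many steps the divisor is reduced. ∎

### Proof of Proposition 3.1(b)

Write $\theta=f^nu$, where $f$ is the canonical section of $\mathcal O(F)$ and $u$ vanishes nowhere. Choose a section $g$ of $\mathcal O(F)$ on the Stein manifold $U'$ that is nonzero at the singular points of $F$. Put $\theta+\eta_s=(f+sg)^nu$.

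The polynomial in (2) then has a single root. So all $a_j$ vanish, and the regluing applies. The new divisor is $nF_s$. It has $F_s$ smooth for small $s\ne0$, because near each singular point $0$ is an isolated critical value of $f/g$.

Finally, take the deformation to the normal cone of the smooth curve. In local coordinates $y=sy'$, the relative form $s^{-n-1}\theta$ extends to the central fibre and has the stated shape there. ∎

## 4. The degeneration formula for spin curves

In §§4–5, domains may be disconnected, but no connected component is contracted.

### 4.1 The orthogonal bundle

Let $(D,L)$ be a spin curve and $Q\subset D$ a finite set of relative points. We use the relative stable maps of Abramovich and Fantechi [AF]. The target $\mathcal Y$ is an expansion of $D$, with cyclic stack structure at its nodes and relative points. The map $f:C\to\mathcal Y$ is étale over those points.

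At each such point we choose the index to be *twice* the least common multiple of the contact orders. The pullback of $Q$ is then divisible by 2. So $L(Q/2)$ is a square root of $\omega^{\log}_{\mathcal Y}$. A generator of each stabilizer acts on it by $-1$.

Assume that all contact orders over the relative points are odd. Put
$$N=f^*L(Q/2),\qquad N'=N^{-1}\otimes\omega_C^{\log},$$
where "log" refers only to the relative points. The map $df:N^2\to\omega_C^{\log}$ gives a complex $[N\to N']$ in degrees $-1,0$. This complex is *acyclic near the preimages of the nodes and relative points of $\mathcal Y$.* Define
$$V=R\pi_*[N\to N'].$$

Serre duality makes $V$ self-dual. A section of $N$ killed by $df$ vanishes on the non-contracted components. It is constant on each connected contracted subcurve, so it vanishes everywhere. Thus $H^{-1}$ vanishes on every fibre, and by duality so does $H^1$. Hence $V$ is a vector bundle. Its rank is the number of branch points,
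$$r=\deg\omega_C^{\log}-\deg f^*\omega^{\log}_{\mathcal Y}.$$

The stabilizers of the relative points of $C$ act nontrivially on $N$ and $N'$. So, with $E=R\pi_*N$, we have $R\pi_*N'=E^\vee[-1]$.

Locally write $E=[A\xrightarrow{d}B]$. Represent the pairing $\mathrm{Sym}^2E\to\mathcal O[-1]$ by a map $\tau:A\to B^\vee$ with $\tau(a)(da)=0$. Then $(d,\tau)$ embeds $A$ as an isotropic subbundle of $B\oplus B^\vee$, and
$$V=A^\perp/A$$
as an orthogonal bundle.

Let $V_{\mathbb R}$ be the quotient of $V$ by a maximal real subbundle on which the real part of the form is negative definite. The space of such choices is contractible. The map $(b,\phi)\mapsto b+\phi^\dagger$ on $B\oplus B^\vee$ has maximal negative definite kernel. It induces an isomorphism
$$V_{\mathbb R}\cong\operatorname{coker}\big(A\to B,\ a\mapsto da+\tau(a)^\dagger\big).\tag{3}$$

Orient $V_{\mathbb R}$ using the complex orientations of $A$ and $B$. This orientation is unchanged by homotopies and by adding acyclic summands, so it is globally defined. It is compatible with direct sums. Let $e(V)$ be the Euler class of $V_{\mathbb R}$.

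We define the *relative spin invariants* by integrating against $e(V)\cap[M]^{\rm vir}$, where $M$ is the space of relative stable maps. With $n$ markings, this class has complex dimension $r/2+n$.

**Lemma 4.1.** *For $Q=\emptyset$, the localized class of $\mathrm{Tot}(L)$ is $e(V)\cap[M]^{\rm vir}$.*

This is the comparison theorem of [KP] in the present case. We prove it directly to fix the orientation.

*Proof.* The data $(A,B,\tau)$ exist globally, by taking $B$ so negative that $H^1(\wedge^2B^\vee)=0$, as in [PV]. The stack of maps to $\mathrm{Tot}(L)$ is $\{da=0\}\subset\mathrm{Tot}(A)$, with obstruction theory $E$ relative to $M$.

The two-form is locally $y\,dz\wedge dy$. So the relative cosection at $a$ is a constant multiple of $\tau(a)$, and it vanishes only at $a=0$. By [CKL, Theorem 2.10], the localized class is the cosection-localized virtual pullback of $[M]^{\rm vir}$.

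Over any subvariety of $M$, the graphs of $a\mapsto R\,da$ lie in the kernel of the cosection. They converge to the normal cone as $R\to\infty$. The localized pullback is therefore the Euler class of $B$ on $\mathrm{Tot}(A)$, localized by the section $da+\tau(a)^\dagger$. This section is real-linear and injective on fibres, so we obtain the Euler class of (3). ∎

**Lemma 4.2.** *The relative spin invariants without insertions are the spin Hurwitz numbers.*

*Proof.* By dimension, $r=0$. So $M$ is the finite groupoid of covers branched only over $Q$. By (3), the sign of a cover is the sign of the real determinant of an antilinear isomorphism $H^0(N)\to H^1(N)$. This is $(-1)^{h^0(N)}$.

The pushforward of $N$ to the coarse curve is $f^*L$ twisted by half the ramification divisor. Its parity is the sign used to define spin Hurwitz numbers. ∎

### 4.2 Degeneration

Let $\mathcal X$ be a one-parameter family of curves with smooth total space and central fibre $D_1\cup_pD_2$. Let $Q$ be a union of disjoint sections.

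The bundle $\omega_{\rm rel}(D_1)$ has even degree on both components, and the family is of compact type. So after étale base change, every theta characteristic on a nearby fibre extends to a square root $\mathcal L$ of $\omega_{\rm rel}(D_1)$. It induces theta characteristics
$$L_1=\mathcal L|_{D_1},\qquad L_2=\mathcal L|_{D_2}(-p),$$
and every pair $(L_1,L_2)$ arises in this way.

**Proposition 4.3.** *The relative spin invariants satisfy the usual degeneration formula, with the sum restricted to partitions with odd parts:*
$$\langle\cdots\rangle^{D,L}=\sum_{\mu\ \rm odd}|\mathrm{Aut}\,\mu|\prod_i\mu_i\ \langle\cdots|\mu\rangle^{D_1,L_1}\,\langle\cdots|\mu\rangle^{D_2,L_2}.$$

For spin Hurwitz numbers, the cancellation of even contact orders is due to Lee and Parker [LP3].

*Proof.* All twisting indices are even, so the pullbacks of $Q$ and $D_1$ to the universal expanded target are divisible by 2. The bundle $\mathcal L((Q-D_1)/2)$ is a square root of $\omega^{\log}$ on which the stabilizer generators act by $-1$. Thus §4.1 defines $e(V)$ on the moduli space of the whole family. We may therefore compute on the central fibre.

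We use the following facts from the proof of the degeneration formula in [AF, §5].

* The central virtual class is a weighted sum of the images of classes $[M_\eta]^{\rm vir}$. Here $\eta$ runs over splittings of the discrete data, with labelled contact orders $\mu_1,\dots,\mu_\ell$.
* The stack $M_\eta$ parametrizes pairs of relative maps with gluing data along a distinguished node of the target.
* The projection $\mathrm{pr}:M_\eta\to M_1\times M_2$ is proper and étale. The class $[M_\eta]^{\rm vir}$ is the pullback of the product of the virtual classes.
* The weight of $\eta$ times $\deg\mathrm{pr}$ is $\prod\mu_i/\ell!$.

The insertions are pulled back by $\mathrm{pr}$. It remains to compute $\mathrm{pr}_*e(V)$.

*Suppose all $\mu_i$ are odd.* The stabilizers of the distinguished nodes of $C$ act nontrivially on $N$. So $E$, with its pairing, is the direct sum of the complexes of the two halves. On each half, the square root agrees with the one defined by $L_i$, up to a 2-torsion line bundle from $M_\eta$. Such a twist does not affect rational Euler classes. Hence
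$$e(V)=\mathrm{pr}^*\big(e(V_1)\,e(V_2)\big).$$

*Suppose some $\mu_i$ is even.* At the $i$-th node of $C$, compose the gluing 2-isomorphism of the two maps with a generator of the stabilizer of the target node. This defines an automorphism $\iota$ of $M_\eta$ over $M_1\times M_2$. It multiplies the gluing of $N$ at that node by $-1$.

Since $[N\to N']$ is acyclic near the node, $\iota^*V=V$ as orthogonal bundles. We claim that the two orientations are opposite. This can be checked at a single point of $M_\eta$.

Normalize the $i$-th node. Let $p',p''$ be its preimages, and let $\tilde N,\tilde N'$ be the pulled-back bundles. Since $\mu_i$ is even, the stabilizer acts trivially on
$$W=\tilde N_{p'}\oplus\tilde N_{p''}.$$
The sum of residues is a nondegenerate quadratic form on this plane. Its two isotropic lines are the graphs of the two gluings.

Put $\tilde E=R\Gamma(\tilde N(-p'-p''))$, so that $\tilde E^\vee[-1]=R\Gamma(\tilde N')$. The construction of §4.1 gives an oriented orthogonal space $\tilde V$ that does not depend on the gluing. Decomposing by supports, $\tilde V=V\oplus W$.

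For the gluing with graph $I\subset W$, there is a triangle $\tilde E\to E\to I$. Choose resolutions $\tilde E=[\tilde A\to B]$ and $E=[A\to B]$ with $A/\tilde A=I$. Then $V=I^\perp/I$ in $\tilde V$, and (3) gives an oriented exact sequence
$$0\to I\to\tilde V_{\mathbb R}\to V_{\mathbb R}\to0.$$
In this sequence $I$ maps isomorphically onto $W_{\mathbb R}$.

The two isotropic lines $\mathbb C(1,\pm\sqrt{-1})\subset\mathbb C^2$ induce opposite orientations on $\mathbb R^2$. This proves the claim. Hence $\iota^*e(V)=-e(V)$, and so $\mathrm{pr}_*e(V)=0$. ∎

In degree one, the formula says that the signs of spin curves multiply.

## 5. Proof of Theorem 5

Fix a degree $d>0$. We use two published results.

**(G)** [Gu] The degree $d$ spin Hurwitz number of a spin curve of genus $h$ and sign $\epsilon$, with odd profiles $\mu^i$, is
$$\sum_{|\lambda|=d}\epsilon^{\ell(\lambda)}w_\lambda^{1-h}\prod_if_{\mu^i}(\lambda).$$
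Here $(f_\mu(\lambda))$ is an invertible matrix of normalized spin characters.

**(P)** [GKLS] Formula (1) holds for $(\mathbb P^1,\mathcal O(-1))$.

*Step 1: a Frobenius algebra.* Insert $\exp\sum x_k\tau_k(1)$ in every invariant. Let $\mathcal A$ be the free $\mathbb C[[x]]$-module on the odd partitions of $d$.

By Proposition 4.3, the invariants of $\mathbb P^1$ with two relative points define an idempotent endomorphism of $\mathcal A$. It is the identity modulo $x$, so it is the identity. The invariants of $\mathbb P^1$ with three and with one relative point then make $\mathcal A$ a commutative Frobenius algebra.

By Lemma 4.2 and (G), this algebra is semisimple modulo $x$, with idempotents indexed by strict partitions. These lift to idempotents $e_\lambda\in\mathcal A$. The counit of $e_\lambda$ has the form $w_\lambda e^{-\Psi_\lambda(x)}$ with $\Psi_\lambda(0)=0$. This defines $\Psi_\lambda$.

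A spin curve with insertions and one relative point defines an element of $\mathcal A$. By Proposition 4.3, its counit is the absolute invariant, and connected sum corresponds to multiplication. Let $\sum_\lambda G_{\lambda,k}(x)e_\lambda$ be the element defined by $\mathbb P^1$ with one insertion $\tau_k(\mathrm{pt})$. Then inserting $\exp\sum y_k\tau_k(\mathrm{pt})$ multiplies the $\lambda$-component by $\exp\sum_ky_kG_{\lambda,k}$.

*Step 2: matching the labels.* By (P),
$$\sum_\lambda w_\lambda\exp\sum_ky_kG_{\lambda,k}(0)=\sum_\lambda w_\lambda\exp\sum_ky_ku_k\sum_{a\in\lambda}a^{2k+1}.$$
Odd power sums separate strict partitions, and distinct exponentials are linearly independent. So the terms on the two sides agree up to a permutation that preserves $w_\lambda$.

Now $w_\lambda$ is $2^{d-\ell(\lambda)}$ times a rational square. The permutation therefore preserves $\ell(\lambda)$ modulo 2. We may thus relabel, keeping (G) valid, so that
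$$G_{\lambda,k}(0)=u_k\sum_{a\in\lambda}a^{2k+1}.\tag{4}$$
Taking lowest-order terms in the variables other than $y$, we also obtain:

**(I)** The series $\exp\sum_ky_kG_{\lambda,k}(x)$ are linearly independent over coefficients that are polynomial in $y$ and power series in the remaining variables.

*Step 3: genus one.* Let $D$ be elliptic, with basis $\alpha,\beta$ of $H^1$ and $\alpha\beta=\mathrm{pt}$. Write
$$t_k=x_k+a_k\alpha+b_k\beta+y_k\alpha\beta.$$
By Step 1, the degree $d$ part of $Z_{D,L}$ is
$$\sum_\lambda\Theta_\lambda(x,a,b)\exp\sum_ky_kG_{\lambda,k}(x).$$
By (G), $\Theta_\lambda(0)=\epsilon^{\ell(\lambda)}$.

We use the elliptic vanishing argument of [OP]. Translations act on $(D,L)$ through multiplication by 2. They preserve $V$, the $\psi$ classes and the obstruction theory. The action map $D\times\mathrm{ev}_1^{-1}(0)\to M$ is finite étale, and $\prod\psi_i^{k_i}e(V)\cap[M]^{\rm vir}$ pulls back to a product with $[D]$. So this class is killed by Pontryagin product with $H_1(D)$.

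Dually, $Z_{D,L}$ is invariant under the substitutions $\alpha\mapsto\alpha+\vartheta$ and $\beta\mapsto\beta+\vartheta$ in $t$, where $\vartheta$ is an odd constant. In coordinates these are
$$(x,b)\mapsto(x+a\vartheta,\ b+y\vartheta),\qquad(x,a)\mapsto(x+b\vartheta,\ a-y\vartheta).$$
By (I), each $\lambda$-term is invariant separately. Dropping $\lambda$ and comparing coefficients of $y$ gives
$$\sum_la_l\partial_l\Theta=0,\qquad\frac{\partial\Theta}{\partial b_k}=\Theta\sum_la_l\partial_lG_k,\qquad\frac{\partial\Theta}{\partial a_k}=-\Theta\sum_lb_l\partial_lG_k.$$

The first equation shows that $\Theta(x,0,0)$ is constant. The other two determine $\Theta$ from that constant. Since $\partial/\partial a_l$ and $\partial/\partial b_k$ anticommute, they also give $\partial_lG_k=\partial_kG_l$.

So $G_{\lambda,k}=\partial_k\Phi_\lambda$ for a unique $\Phi_\lambda$ with $\Phi_\lambda(0)=0$. This defines $\Phi_\lambda$. The series $\exp\int_D\Phi_\lambda(t)$ has the same dependence on $y$ and the same invariance as the $\lambda$-term. Hence the $\lambda$-term equals $\epsilon^{\ell(\lambda)}\exp\int_D\Phi_\lambda(t)$.

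*Step 4: any genus.* Put
$$\Omega_\lambda(D)=\tfrac12\sum_{k,l}\partial_k\partial_l\Phi_\lambda(x)\int_Dt_k^{\rm odd}t_l^{\rm odd}.$$
Then $\int_D\Phi_\lambda(t)=\sum_ky_kG_{\lambda,k}+\Omega_\lambda(D)$.

Every spin curve of genus $h$ is deformation equivalent to a connected sum of $h$ elliptic spin curves $D_j$, whose signs $\epsilon_j$ have product $\epsilon$. By Step 3, the element of $\mathcal A$ defined by $D_j$ with its odd insertions has $\lambda$-component
$$\epsilon_j^{\ell(\lambda)}\,w_\lambda^{-1}\exp\big(\Psi_\lambda+\Omega_\lambda(D_j)\big).$$
Multiply these elements and the point insertions, and apply the counit. Since $\Omega_\lambda(D)=\sum_j\Omega_\lambda(D_j)$, this gives Theorem 5. Formula (1) follows from (4). ∎

## 6. Proofs of Theorems 4 and 1

### Proof of Theorem 4

Choose any nonzero two-form on $S$. Its divisor is nef and big, hence numerically connected [BHPV, VII.6]. By Proposition 3.1, its germ is equivalent to $\mathrm{Tot}(L)$ for a spin curve $(D,L)$. By adjunction, $D$ has genus $K^2+1$.

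Restriction and transport along the chain of families give the homomorphism $\rho$, and they carry $[D]$ to $K$. Proposition 2.2 gives the equality of invariants.

It remains to find the sign. On every germ in the chain, the restriction $L$ of $K_U$ to the divisor is a square root of its dualizing sheaf. Mumford's proof [Mu] that $h^0(L)$ is constant modulo 2 applies to these Gorenstein curves. Indeed, for a sufficiently ample effective Cartier divisor $H$, the space $H^0(L)$ is the intersection of the maximal isotropic subspaces
$$H^0(L(H))\quad\text{and}\quad H^0(L/L(-H))$$
of $H^0(L(H)/L(-H))$ with its residue form. All three spaces form vector bundles in families.

On $S$, the sequence $0\to\mathcal O\to K\to L\to0$ gives
$$h^0(L)=p_g-1+h^1(\mathcal O)-\operatorname{rank}\big(H^1(\mathcal O)\xrightarrow{\theta}H^1(K)\big).$$
The last map is skew under Serre duality, so its rank is even, as in [MP, Lemma 1]. Thus $h^0(L)\equiv\chi(\mathcal O_S)$ modulo 2. ∎

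### Multiple fibres

**Lemma 6.1.** *Let $\mathcal N$ be a line bundle of exact order $m\ge2$ on an elliptic curve $C'$. Let $C\to C'$ be the cyclic cover of degree $m$ that trivializes it. The partition function of $(\mathrm{Tot}\,\mathcal N,\ y^{m-1}dz\wedge dy)$ is $Z_{C,\mathcal O}/Z_{C',\mathcal O}$. Here insertions are pulled back to $C$, and $[C]=m[C']$.*

*Proof.* More generally, suppose $\mathcal N^{n+1}$ is trivial and the form is $y^n\,dz\wedge dy$. Let $M$ be the space of connected genus $g$ maps to $C'$. Let $M'$ be the open and closed substack where $f^*\mathcal N$ is trivial. Write $c=c_{g-1}(\mathbb E^\vee)$, where $\mathbb E$ is the Hodge bundle. We again apply [CKL, Theorem 2.10].

Off $M'$, the bundle $f^*\mathcal N$ has no sections. The obstruction bundle $R^1\pi_*f^*\mathcal N$ has rank $g-1$. Its Euler class is $c$, by Grothendieck–Riemann–Roch.

Over $M'$, the maps to $\mathrm{Tot}\,\mathcal N$ form a torsion line bundle with fibre coordinate $y$. The relative obstruction bundle is a torsion twist of $\mathbb E^\vee$. The cosection is $y^n$ times the surjection given by pairing with $f^*dz$. The kernel of this surjection has Euler class $c$, and $y\mapsto\bar y^n$ has degree $-n$.

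So the localized class is
$$c\cap\big([M]^{\rm vir}-(n+1)[M']^{\rm vir}\big).$$
For $\mathcal N=\mathcal O$ and $n=1$, this is $-c\cap[M]^{\rm vir}$. For $\mathcal N$ of order $m=n+1$, the space of maps to $C$ is an étale cover of $M'$ of degree $m$. The lemma follows by exponentiating. ∎

### Proof of Theorem 1

Fix a nonzero two-form on $S_0$. By deformation invariance, we may assume that $S$ is the blow-up of $S_0$ at distinct points off its divisor. Then $Z'_S$ is a product over the connected components of the canonical divisor.

Each exceptional curve contributes $Z(E_j,1)$, by Propositions 2.2 and 3.1(b) and Theorem 5. In case 1 there is nothing else. Case 2 follows from Theorems 4 and 5. By the classification of surfaces, only case 3 remains.

By Kodaira's formula, the divisor on $S_0$ is $\sum(m_i-1)F_i$ plus $2h-2+\chi(\mathcal O_S)$ full fibres, counted with multiplicity. Near a fibre of multiplicity $m\ge1$, the form is $z^e\theta_0$. Here $z$ is a coordinate on the base, and the divisor of $\theta_0$ is $(m-1)/m$ times the fibre.

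Deform this germ to $(z^e-s)\theta_0$. The full fibres become distinct smooth fibres with trivial normal bundle. Each contributes $Z(F,-1)$.

The germs with divisor $(m_i-1)F_i$ remain. The curve $F_i$ is reduced, and $\mathcal O_{F_i}(F_i)$ has exact order $m_i$ [BHPV, V.7 and III.8]. Proposition 3.1(b) deforms $F_i$ to a smooth elliptic curve.

By adjunction, the order of its normal bundle divides $m_i$. It cannot be smaller. Otherwise, by semicontinuity, a smaller power of $\mathcal O_{F_i}(F_i)$ would have a section, and having degree zero on every component it would be trivial. Lemma 6.1 now gives the factor $Z(F,-1)/Z(F_i,-1)$. ∎

### Proof of Corollary 6

By [DKO, CK], the series $\sum\mathrm{SW}(\beta)T^\beta$ is obtained from the product in Theorem 1 by replacing each $Z(\delta,\epsilon)$ with $1+\epsilon T^\delta$.

For $t_k\in H^2(S)$, formula (4) gives
$$Z(\delta,\epsilon)=\sum_\lambda w_\lambda^{-\delta\cdot\delta}\prod_{a\in\lambda}\epsilon T_a^\delta,\qquad T_a^\delta=q^{a\delta}\exp\sum_ku_ka^{2k+1}\,\delta\cdot t_k.$$
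When $\delta^2=0$, this is $\prod_a(1+\epsilon T_a^\delta)$. The classes in different factors are orthogonal, so expanding the product gives the stated formula. ∎

## 7. The Virasoro constraints and the closed formulas

Let $\mathsf b$ act on $H^{p,q}(S)$ by $p-\frac12$. Let $[z]^k_i$ be the elementary symmetric function $e_{k+1-i}(z,z+1,\dots,z+k)$. Put $\tilde t_1=t_1-1$, and $\tilde t_m=t_m$ otherwise.

For a function $\mathcal F(t)$, define the gradients $\nabla_m\mathcal F$ by $d\mathcal F=\sum_m\int_Sdt_m\,\nabla_m\mathcal F$. Set $\nabla_m=0$ for $m<0$. The Virasoro operators $L_k$, $k\ge-1$ (see [GP, GWY]), are given by
$$\begin{aligned}e^{-\mathcal F}L_ke^{\mathcal F}={}&\sum_{i,m}\int_S(-K)^i\big([\mathsf b+m]^k_i\,\tilde t_m\big)\nabla_{m+k-i}\mathcal F\\&+\frac12\sum_{i,m}(-1)^{m+1}\int_S(-K)^i\big([\mathsf b-m-1]^k_i\,\nabla_m\mathcal F\big)\nabla_{k-m-i-1}\mathcal F\\&+\frac12\int_S(-K)^{k+1}t_0^2+\Delta_k\mathcal F+\mathrm{const}.\end{aligned}\tag{5}$$
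Here $\Delta_k\mathcal F$ is the second line with each product of first derivatives replaced by the second derivative. The constant is $\frac1{48}\int_S(c_2-2K^2)$ for $k=0$, and zero otherwise.

The conjecture asserts that $L_kZ_S=0$. The operators are homogeneous for the grading by virtual dimension, so nothing is lost by omitting the genus variable.

### Proof of Theorem 3

The degree zero virtual class is $e(T_S\otimes\mathbb E^\vee)$. As in [GP], it follows that
$$\log Z_S^0=\int_S\big(F_0(t)+c_2F_1(t)+KA(t)+K^2B(t)\big).$$
Here $F_0,F_1$ are the genus 0 and genus 1 potentials of a point. The series $A$ and $B$ collect the $\lambda_g\lambda_{g-1}$ and $\lambda_g\lambda_{g-2}$ Hodge integrals.

Take divisor classes $\delta_j$ with $K\delta_j=\delta_j^2$ and $\delta_i\delta_j=0$ for $i\ne j$. Take strict partitions $\lambda^j$, and put
$$\mathcal F=\log Z_S^0+\sum_j\int_S\big(\delta_j\Phi_{\lambda^j}(t)+\delta_j^2\Psi_{\lambda^j}(t)\big).$$
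Expand the denominators in Theorem 1 as geometric series. Each $q$-coefficient of $Z_S$ is then a finite linear combination of series $e^{\mathcal F}$ of this form. So it suffices to show that (5) vanishes for every such $\mathcal F$.

Write $t=x+y+z$, with components in $H^{0,*}$, $H^{1,*}$ and $H^{2,*}$ respectively. Each component is even, including its odd-cohomology terms. Expand (5) by Taylor's formula in $y$ and $z$. The operator $\mathsf b$ acts on each term by a scalar, and only terms with $p=2$ survive integration.

In $\Delta_k\mathcal F$, the two derivatives already supply a class of top degree. So only $F_0$ contributes. Its coefficients are universal combinations of the numbers $\chi(\Omega^p_S)$, which are linear in $K^2$ and $c_2$.

Therefore (5) has the form
$$\begin{aligned}\int_S\Big(&\sum_m z_mR_m+\sum_{m,l} y_my_lR_{ml}+K\sum_m y_mR'_m+K^2R''+c_2R'''\\&+\sum_j\Big(\delta_j\sum_my_mR_{\lambda^j,m}+\delta_j^2R_{\lambda^j}\Big)\Big).\end{aligned}$$
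All the $R$'s are power series in $x$ that do not depend on $S$, and $R_{ml}$ is symmetric.

The Virasoro conjecture holds for the toric Fano surfaces $\mathbb P^2$ and $\mathbb F_1$ [Gi, Te]. In degree zero, $\mathbb P^2$ gives $R_m=R_{ml}=R'_m=0$. The two surfaces have $(K^2,c_2)=(9,3)$ and $(8,4)$, so $R''=R'''=0$.

Let $E\subset\mathbb F_1$ be the exceptional curve. All maps of class $dE$ land in $E$. By Theorem 5, the coefficient of $q^{dE}$ in $Z_{\mathbb F_1}$ is
$$Z^0_{\mathbb F_1}\sum_{|\lambda|=d}w_\lambda\exp\int\big(E\,\Phi_\lambda(t)+E^2\,\Psi_\lambda(t)\big).$$
This is annihilated by $L_k$. By (I), so is each summand. Hence $R_{\lambda,m}=R_\lambda=0$ for every $\lambda$, and (5) vanishes on every $S$. ∎

### Proof of Theorem 2

For $k=-1$, the identities $R_{\lambda,m}=R_\lambda=0$ together with (4) give the stated equations for $\partial_0$.

Now let $k\ge0$ and set $x_0=0$. Every monomial of $F_0$ is divisible by $x_0^3$, so its first and second derivatives vanish. Put
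$$\mathcal V_k=\sum_{l\ge1}[l-\tfrac12]^k_0\,\tilde x_l\,\partial_{l+k},\qquad G_m=\partial_m\Phi_\lambda,\qquad A_m=\partial_mA.$$
By (5), the identities $R_{\lambda,m}=0$ and $R_\lambda=0$ read
$$\mathcal V_kG_m=-[m+\tfrac12]^k_0\,G_{m+k},\tag{6}$$
$$\mathcal V_k\Psi_\lambda=\sum_{l\ge1}[l-\tfrac12]^k_1\,\tilde x_lG_{l+k-1}-\sum_{m+n=k-1}\frac{(2m+1)!!\,(2n+1)!!}{2^{k+2}}(G_m+2A_m)G_n.\tag{7}$$
The identity $R'_m=0$ says that the $A_m$ also satisfy (6).

At the origin, $\mathcal V_k$ is a nonzero multiple of $\partial_{k+1}$. By induction on the order in $x$, solutions of (6) and (7) are determined by their constant terms. It remains to verify the proposed formulas.

Let $\kappa_k=(-1/4)^k/2^{k+1}$. Then
$$[l-\tfrac12]^k_0\,u_{l+k-1}=\kappa_k(2l-1)u_{l-1}.\tag{8}$$
Applying $\mathcal V_k$ to the defining equation $\sum_lu_{l-1}\tilde x_l\varphi_a^{2l-1}=-a$ gives
$$\mathcal V_k\varphi_a=-\kappa_k\varphi_a^{2k+1}.\tag{9}$$
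By (8) and (9), the series $u_m\varphi_a^{2m+1}$ solve (6). With (4), this proves the formula for $G_m$.

Faber's evaluation (see [Fa, GP]) is
$$A_m(0)=\int_{\overline M_{m+1,1}}\psi^m\lambda_{m+1}\lambda_m=-\tfrac12u_m\zeta(-2m-1).$$
So the same argument gives $2A_m=-u_m\sum_b^{\rm reg}\varphi_b^{2m+1}$.

From (8), (9) and the defining equation we obtain
$$\mathcal V_kJ_a=\kappa_k\sum_{l\ge1}(2l-1)(H_{l+k}-H_{l-1})\,u_{l-1}\tilde x_l\,\varphi_a^{2l+2k-1},$$
$$\mathcal V_k\Lambda(a,b)=2\kappa_k\sum_{m+n=k-1}\varphi_b^{2m+1}\varphi_a^{2n+1}.$$
Since $[l-\frac12]^k_1=[l-\frac12]^k_0\,(H_{l+k}-H_{l-1})$, the first identity summed over $a\in\lambda$ is the first sum in (7). For $m+n=k-1$ we have
$$\frac{(2m+1)!!\,(2n+1)!!}{2^{k+2}}\,u_mu_n=-2\kappa_k,$$
so the second identity accounts for the second sum. The stated $\Psi_\lambda$ therefore satisfies (7), and it vanishes at $x=0$. ∎

**Checks.** For $d=1,2$, formula (1) gives the Maulik–Pandharipande formulas proved in [KL1]. For an exceptional curve, Theorem 2 gives $\langle\tau_2(1)\rangle_{1,E}=-\partial_2\Psi_{(1)}(0)=1/24$, which agrees with the genus one topological recursion relation.

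## References

[AF] D. Abramovich, B. Fantechi, *Orbifold techniques in degeneration formulas*, arXiv:1103.5132.

[BF] K. Behrend, B. Fantechi, *The intrinsic normal cone*, Invent. Math. 128 (1997).

[BHPV] W. Barth, K. Hulek, C. Peters, A. Van de Ven, *Compact complex surfaces*, 2nd ed., Springer, 2004.

[CK] H.-L. Chang, Y.-H. Kiem, *Poincaré invariants are Seiberg–Witten invariants*, Geom. Topol. 17 (2013).

[CKL] H.-L. Chang, Y.-H. Kiem, J. Li, *Torus localization and wall crossing for cosection localized virtual cycles*, arXiv:1502.00078.

[DKO] M. Dürr, A. Kabanov, C. Okonek, *Poincaré invariants*, Topology 46 (2007).

[EOP] A. Eskin, A. Okounkov, R. Pandharipande, *The theta characteristic of a branched covering*, Adv. Math. 217 (2008).

[Fa] C. Faber, *A conjectural description of the tautological ring of the moduli space of curves*, in Moduli of curves and abelian varieties, Vieweg, 1999.

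[Gi] A. Givental, *Gromov–Witten invariants and quantization of quadratic Hamiltonians*, Mosc. Math. J. 1 (2001).

[GKLS] A. Giacchetto, R. Kramer, D. Lewański, A. Sauvaget, *The spin Gromov–Witten/Hurwitz correspondence for $\mathbb P^1$*, J. Eur. Math. Soc. (2025), arXiv:2208.03259.

[GP] E. Getzler, R. Pandharipande, *Virasoro constraints and the Chern classes of the Hodge bundle*, Nucl. Phys. B 530 (1998).

[Gu] S. Gunningham, *Spin Hurwitz numbers and topological quantum field theory*, Geom. Topol. 20 (2016).

[GWY] S. Guo, L. Wu, L. You, *Virasoro operators for relative Gromov–Witten theory*, arXiv:2611.30566.

[KL1] Y.-H. Kiem, J. Li, *Gromov–Witten invariants of varieties with holomorphic 2-forms*, arXiv:0707.2986.

[KL2] Y.-H. Kiem, J. Li, *Localizing virtual cycles by cosections*, J. Amer. Math. Soc. 26 (2013).

[KP] Y.-H. Kiem, H. Park, *Cosection localization via shifted symplectic geometry*, arXiv preprint, April 2025.

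[Le] J. Lee, *A square root of Hurwitz numbers*, Manuscripta Math. 162 (2020).

[LP1] J. Lee, T. Parker, *A structure theorem for the Gromov–Witten invariants of Kähler surfaces*, arXiv:math/0610570.

[LP2] J. Lee, T. Parker, *An obstruction bundle relating Gromov–Witten invariants of curves and Kähler surfaces*, arXiv:0909.3610.

[LP3] J. Lee, T. Parker, *Spin Hurwitz numbers and the Gromov–Witten invariants of Kähler surfaces*, Comm. Anal. Geom. 21 (2013).

[MP] D. Maulik, R. Pandharipande, *New calculations in Gromov–Witten theory*, arXiv:math/0601395.

[Mu] D. Mumford, *Theta characteristics of an algebraic curve*, Ann. Sci. École Norm. Sup. 4 (1971).

[OP] A. Okounkov, R. Pandharipande, *Virasoro constraints for target curves*, Invent. Math. 163 (2006).

[Pa] J. Pardon, *Universally counting curves in Calabi–Yau threefolds*, arXiv:2308.02948.

[PV] A. Polishchuk, A. Vaintrob, *Algebraic construction of Witten's top Chern class*, Contemp. Math. 276 (2001).

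[Si] Y.-T. Siu, *Every Stein subvariety admits a Stein neighborhood*, Invent. Math. 38 (1976).

[Ta] C. Taubes, *Seiberg–Witten and Gromov invariants for symplectic 4-manifolds*, International Press, 2000.

[Te] C. Teleman, *The structure of 2D semi-simple field theories*, Invent. Math. 188 (2012).
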